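# Formal equivalence of analytic maps implies $C^k$ equivalence for every finite $k$, but not $C^\infty$ equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two real analytic map germs, with arbitrary singularities, are formally right-left equivalent if and only if they are subanalytically $C^k$ equivalent for every finite $k$. They need not be $C^\infty$ equivalent, which answers a problem of Shiota. We also prove that smoothly equivalent Nash maps between compact Nash manifolds are semialgebraically $C^k$ equivalent for every finite $k$. Both positive results follow from one stability theorem, valid for any rooted tree of maps.

## 1. Introduction

Two maps $f,g$ are *(right-left) equivalent* if $g\circ\tau=\pi\circ f$ for some diffeomorphisms $\tau$ of the source and $\pi$ of the target. Classification arguments often produce only formal or $C^\infty$ diffeomorphisms. One wants to replace them by diffeomorphisms as tame as $f$ and $g$.

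### Known results

When $\pi=\mathrm{id}$, Artin's theorem [A] shows that formal equivalence of analytic germs implies analytic equivalence. Right-left equivalence is a nested approximation problem, and nested approximation fails for analytic equations (Gabrielov [G]). The best previous results are these.

- Formally equivalent Nash germs are Nash equivalent (Shiota [S2]). Kerner extended this to singular spaces and to rooted trees of algebraic maps [K1, K2].
- Formally equivalent analytic germs are analytically equivalent if they have finite singularity type (Shiota [S1, Fact 1.7]), or more generally weakly finite singularity type (Kerner [K1]).
- In general, even $C^\infty$ equivalent analytic germs need not be analytically equivalent [S2]. That paper ends with the problem of whether formally equivalent analytic germs are always $C^\infty$ equivalent.
- Analytically equivalent Nash maps between compact Nash manifolds are Nash equivalent, but $C^\infty$ equivalent ones need not be [S2].
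- For *linear* equations $A\cdot(G\circ\varphi)=h$ in an unknown $G$, there are existence theorems for $C^k$ solutions with loss of derivatives. These are due to Bierstone–Milman–Pawłucki [BMP] and Bierstone–Campesato–Milman [BCM].

To my knowledge, it was not known whether formally equivalent analytic germs are even topologically equivalent.

### New results

**Theorem A.** *For real analytic germs $f,g:(\mathbb R^n,0)\to(\mathbb R^m,0)$, the following are equivalent:*

1. *$f$ and $g$ are formally equivalent;*
2. *they are $C^k$ equivalent for every finite $k$;*
3. *for every finite $k$, they are equivalent by subanalytic $C^k$ diffeomorphisms.*

*The diffeomorphisms in (3) can be chosen with the same $k$-jets as any given formal equivalence.*

In particular, the formal type of any analytic map germ determines its topological type and its bi-Lipschitz type. This includes holomorphic germs, viewed as real germs.

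The next theorem answers Shiota's problem negatively and shows that Theorem A is optimal.

**Theorem B.** *There are analytic germs $(\mathbb R^3,0)\to(\mathbb R^5,0)$ that are formally equivalent but not $C^\infty$ equivalent.*

**Theorem C.** *Let $f,g:Y\to Y'$ be Nash maps between compact Nash manifolds. For every $k\ge1$ there is $r$ such that every $C^r$ equivalence between $f$ and $g$ is a $C^k$ limit of semialgebraic $C^k$ equivalences. The same holds for analytic maps of compact analytic manifolds, with "subanalytic" in place of "semialgebraic".*

Here too $k=\infty$ is impossible. A semialgebraic $C^\infty$ map is Nash, so the global counterexample in [S2] applies.

We prove Theorems A and C in greater generality, in two respects.

**Trees of maps.** Take a finite rooted tree with a space at each vertex $v$, and maps $f_v,g_v$ from that space to the space at the parent $v^+$. An equivalence is a family of diffeomorphisms with $g_v\circ\tau_v=\tau_{v^+}\circ f_v$. This covers multigerms, compositions and unfoldings. Loops cannot be allowed: Cremer's germs $e^{2\pi i\alpha}z+z^2$ are formally, but not topologically, conjugate to rotations.

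**Other tame classes.** The maps may be any $C^\infty$ maps definable in a polynomially bounded o-minimal expansion of $\mathbb R$ with $C^\infty$ cell decomposition. The $C^k$ equivalences obtained are definable in the same structure. Besides the semialgebraic and globally subanalytic structures, this covers the quasianalytic Denjoy–Carleman classes of [RSW].

### Method

We correct an approximate equivalence along sets of increasing dimension. At generic points, the equation for jets of equivalences has a smooth solution set, cut out with the expected rank. Its solvability then propagates along the fibres of the map by analytic continuation. So it suffices to solve the problem first, to much higher order, on the non-generic set and at one point of each component of each fibre. These points form a set of smaller dimension.

The idea of trading derivatives for an induction over strata comes from the linear theory [BMP, BCM]. Lemma 4 is in the spirit of the smoothness of isosingular loci [E, HM]. The example for Theorem B follows the idea of Pawłucki's examples [P].

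## 2. Preliminaries

Fix a structure as above. "Definable" allows real parameters, and "smooth" means $C^\infty$. We use the standard facts on cell decomposition, dimension, definable choice and definable $C^k$ cut-off functions [DM]. We also use two results of Miller; see [M, DM].

**(F1)** If $\phi(a,s)$ is definable, there is an integer $\nu$ such that, for each $a$, the estimate $\phi(a,s)=O(s^\nu)$ as $s\to0^+$ implies $\phi(a,s)=0$ for all small $s>0$.

**(F2)** A smooth definable function on a connected smooth definable manifold vanishes identically if its Taylor series vanishes at one point.

**Lemma 1.** *Let $t:Y\to(0,1)$, $\sigma:Y\to(0,1]$ and $\phi:Y\to\mathbb R$ be definable. Suppose $\phi$ is bounded on each set $\{t=t',\ \sigma\ge s\}$ with $s>0$. Then there is $M$ such that $|\phi|\le(t\sigma)^{-M}$ wherever $t$ is small enough.*

*Proof.* Let $\Phi(t',s)$ be the supremum of $|\phi|$ on this set, or $0$ if the set is empty. The points near which $\Phi$ is unbounded form a definable set of dimension at most 1. Since $\Phi$ is nonincreasing in $s$, if this set contains $(t',s)$ then it contains $\{t'\}\times(0,s)$. So it lies over finitely many values of $t'$. Choose $t_1>0$ below all of them.

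By compactness, $\sup\{\Phi(t',s):t'\le t_1,\ s\le 1,\ t's\ge\lambda\}$ is finite. It is definable in $\lambda$, so it is at most $\lambda^{-M}$ for small $\lambda$. ∎

### Clean zeros

Let $E(a,z)$ be a smooth definable vector-valued map on an open definable set $\Omega$ in a product of Euclidean spaces. Fix $c\ge0$, and let $\Omega_c$ be the open set where $\operatorname{rank}\partial_zE\ge c$.

Call $(a,z)\in\Omega_c$ a *clean zero of rank $c$* if $E(a,z)=0$ and the zero set of $E(a,\cdot)$ is a submanifold of codimension $c$ near $z$. Let $V$ be the set of these points, and put $V_a=\{z:(a,z)\in V\}$.

For a set $I$ of $c$ components of $E$, let $\Omega_I$ be the set where $\partial_zE_I$ has rank $c$. By the implicit function theorem, $\Omega_I\cap\{E_I=0\}$ has smooth definable local charts
$$(\text{neighbourhood of }a)\times\beta,\qquad \beta\text{ a ball},$$
which preserve $a$. We call them *product charts*. By (F2):

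> **(2.1)** A slice $\{a\}\times\beta$ lies in $V$ if $E$ vanishes identically on it. Otherwise it is disjoint from $V$.

It follows that $V$ is definable and closed in $\Omega_c$.

**Lemma 2.** *Let $G_b$ be a definable family of smooth vector-valued maps on smooth submanifolds $Y_b$ of a Euclidean space. There is $\nu$, independent of $b$, with the following property. Suppose that $c$ components $G_{b,I}$ form a submersion at $\zeta\in Y_b$. Suppose also that $G_b=O(|\cdot-\zeta|^\nu)$ on a smooth submanifold $\Sigma\ni\zeta$ of codimension $c$ in $Y_b$. Then $G_b$ vanishes on $\{G_{b,I}=0\}$ near $\zeta$.*

*Proof.* Take $\nu\ge2$ from (F1), for all the functions
$$\phi_I(b,\zeta,s)=\sup\{\min(1,|G_b(\zeta')|):\ G_{b,I}(\zeta')=0,\ |\zeta'-\zeta|\le s\}.$$
The manifolds $\Sigma$ and $Y'=\{G_{b,I}=0\}$ have the same tangent space at $\zeta$. In coordinates that include $G_{b,I}$, the manifold $\Sigma$ is therefore the graph over $Y'$ of a function that is $O(|\cdot-\zeta|^\nu)$. Hence $G_b=O(|\cdot-\zeta|^\nu)$ on $Y'$, and (F1) applies. ∎

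Put
$$\omega(\zeta)=\min\{\operatorname{dist}(\zeta,\text{complement of }\Omega_c),\ (1+|\zeta|)^{-1}\}.$$
This function is 1-Lipschitz. For $\rho>0$, the set $\{\omega\ge\rho\}$ is a compact subset of $\Omega_c$.

**Lemma 3.** *Given $k$, there is $M\ge2$ such that the following holds for all small $\rho>0$. If $\zeta_0\in V$ and $\omega(\zeta_0)\ge\rho$, there are a set $I$ and a $C^{k+1}$ map $P$ on the ball $B(\zeta_0,4\rho^M)\subset\Omega$ such that:*

- *(a) $(a,P(a,z))\in\Omega_I\cap\{E_I=0\}$;*
- *(b) the derivatives of $P$ of order at most $k+1$ are bounded by $\rho^{-M}$, and $|P(a,z)-z|\le\rho^{-M}|E(a,z)|$;*
- *(c) if $|(a,z)-\zeta_0|<2\rho^M$ and $\operatorname{dist}(z,V_a)<2\rho^M$, then $P(a,z)$ is the unique point of $V_a$ nearest to $z$.*

*Proof.* Let $N_I\subset\Omega$ be the set of points near which the following holds: $\{E_I(a,\cdot)=0\}$ has a unique point $P_I(a,z)$ nearest to $z$, the map $P_I$ is $C^{k+1}$, and it satisfies (a). The set $N_I$ is open and definable. It contains $\Omega_I\cap\{E_I=0\}$ by the tubular neighbourhood theorem with parameters. On $N_I$, the quantity $|P_I-z|$ is locally bounded by a multiple of $|E_I|$.

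The sets $N_I$ cover the compact set $V\cap\{\omega\ge\rho\}$. So for all small $\delta>0$, each ball of radius $4\delta$ centred in this compact set lies in some $N_I$, with $P_I$ satisfying the bounds (b) on the ball with constant $1/\delta$. The supremum of such $\delta\le1$ is a positive definable function of $\rho$. It therefore exceeds some $\rho^M$. This proves (a) and (b).

For (c), take $z_1\in V_a$ with $|z_1-z|<2\rho^M$. The map $P(a,\cdot)$ sends the segment from $z_1$ to $z$ to a path starting at $z_1$. By (a) and (2.1), this path stays in $V_a$. Thus $P(a,z)\in V_a$. It is the unique nearest point because $V_a\subset\{E_I(a,\cdot)=0\}$. ∎

## 3. The equation for jets of equivalences

Fix a finite rooted tree, with a Euclidean space $X_v$ at each vertex. By adding a vertex, we assume that the root space is a point. Let $X=\bigsqcup X_v$, with distinct components at infinite distance.

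A *diagram* is a smooth definable map $f:U\to X$ on an open definable set $U\subset X$, which fixes the root point and sends $U\cap X_v$ into $X_{v^+}$. A *transformation* is a map $\tau:X\to X$ that preserves each $X_v$. For two diagrams $f,g$ on $U$, put
$$e_\tau=g\circ\tau-\tau\circ f .$$
Ordinary right-left equivalence is the case $\mathbb R^n\to\mathbb R^m\to\text{point}$.

A *configuration* is a family $x=(x_u)_{u\in\Gamma}$ of points of $U$, indexed by a finite tree $\Gamma$ with root $o$, such that $f(x_u)=x_{u^+}$ for $u\neq o$. Put $o^+=*$ and $x_*=f(x_o)$.

We write an $r$-jet of a transformation at $x_u$ as a polynomial $q_u$ in $w-x_u$, and use its coefficients as coordinates. For $z=(q_u)_{u\in\Gamma}$ and $p=q_*$, set
$$E^r(x,p;z)=\Big(j^r_{x_u}\big(g\circ q_u-q_{u^+}\circ f\big)\Big)_{u\in\Gamma}.$$
The parameter is $a=(x,p)$ and the unknown is $z$. In the $u$-component we regard $q_{u^+}$ as centred at $f(x_u)$. The formula then makes sense even if $x$ is not a configuration. So $E^r$ is smooth and definable on the open set where the points $x_u$ and $q_u(x_u)$, $u\in\Gamma$, lie in $U$.

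Let $H^r(x;z)$ be the same map with $g=f$ and $p=\mathrm{id}$. At a configuration it vanishes for $z=\mathrm{id}$. Its $z$-differential there is
$$\Lambda_r(x)\,\xi=\Big(j^r_{x_u}\big(df\cdot\xi_u-\xi_{u^+}\circ f\big)\Big)_{u\in\Gamma},\qquad \xi_*=0 .$$

**Lemma 4.** *Let $x(y)$ be a smooth definable family of configurations, parametrized by a connected smooth definable manifold. For all large $r$, the identity is a clean zero of $H^r(x(y);\cdot)$ at every $y$ where $\Lambda_r(x(y))$ attains its maximal rank over the family.*

*Proof.* Let $\mathfrak g_r=\ker\Lambda_r$. Let $B_r$ be the space of values $(\xi_u(x_u))_u$ of elements of $\mathfrak g_r$, and let $\mathfrak g_r^0\subset\mathfrak g_r$ consist of the elements with zero values. The spaces $B_r$ decrease with $r$.

By (F2) and Baire's theorem, there is a dense set of $y$ where, for every $r$, the matrices defining $\mathfrak g_r$ and $\mathfrak g^0_r$ have maximal rank. On this set, $\dim B_r=\dim\mathfrak g_r-\dim\mathfrak g_r^0$ is independent of $y$. Hence there is $r_0\ge1$ such that $B_r=\bigcap_jB_j$ for all $r\ge r_0$ at all these points. Since $V$ is closed in $\Omega_c$, it suffices to prove cleanness at such a point, for $r\ge r_0$.

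Write $q_u(x_u+w)=b_u+\gamma_u(w)$ with $\gamma_u(0)=0$, and put $b_*=x_*$, $\gamma_*=\mathrm{id}$. Near the identity, $\gamma=(\gamma_u)_{u\in\Gamma}$ lies in the algebraic group of tuples of invertible $r$-jets fixing 0. Define
$$J(b)=\big(j^r_0[f(b_u+w)-b_{u^+}]\big)_u,\qquad \gamma\cdot J(x)=\big(\gamma_{u^+}\circ J(x)_u\circ\gamma_u^{-1}\big)_u .$$
Composing the $u$-component on the right with $\gamma_u^{-1}$ is an invertible linear operation. It turns $H^r$ into $J(b)-\gamma\cdot J(x)$.

The orbit map $\gamma\mapsto\gamma\cdot J(x)$ has constant rank. Near the identity it is thus a submersion onto a manifold $\{\phi=0\}$, where $\phi$ is a Nash submersion. Its fibres have dimension $\dim\mathfrak g_r^0$, and
$$\ker d(\phi\circ J)(x)=B_r .$$
It suffices to prove that $\{\phi\circ J=0\}$ is a manifold of dimension $m=\dim B_r$ near $x$. The zero set of $H^r$ is then a manifold of dimension $m+\dim\mathfrak g_r^0=\dim\mathfrak g_r$, as required.

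An inverse sequence of nonempty finite-dimensional affine spaces has nonempty limit. So every element of $B_r=\bigcap_jB_j$ is the value of a tuple of formal vector fields satisfying $df\cdot\xi_u=\xi_{u^+}\circ f$. Choose such tuples $\xi^1,\dots,\xi^m$ whose values form a basis of $B_r$. The formal flows
$$\Phi_{u,s}=\exp(s_1\xi^1_u)\circ\dots\circ\exp(s_m\xi^m_u)$$
are power series in $s$ and $w-x_u$. They satisfy $f\circ\Phi_{u,s}=\Phi_{u^+,s}\circ f$, with $\Phi_{*,s}=\mathrm{id}$.

Their $r$-jets in $w$ give a formal solution $(b(s),\gamma(s))$ of $H^r=0$. Thus $\phi(J(b(s)))=0$, and $b(s)$ is a formal immersion.

Now take a maximal set of components of $\phi\circ J$ with independent differentials at $x$. They define an $m$-dimensional manifold, which $b(s)$ parametrizes formally. The other components have zero Taylor series on this manifold, so they vanish on it by (F2). ∎

## 4. The stability theorem

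Fix the following data:

- diagrams $f,g:U\to X$;
- a definable family of compact sets $D_t$, for small $t>0$, lying in a fixed compact subset of $U$ and satisfying $f(D_t)\subset D_t$;
- a finite, possibly empty, set $\Pi\subset\bigcap_t D_t$ with $f(\Pi)\subset\Pi$, and a prescribed $\ell$-jet of a transformation at each point of $\Pi$.

Write $\|\cdot\|_R$ for the $C^R$ norm on $X$. A transformation $\tau$ is *$(R,L)$-admissible on $D_t$* if it is definable and $C^R$, has the prescribed jets, and satisfies $\|\tau\|_R\le L$ and
$$|\det d\tau(w)|\ge1/L,\qquad \operatorname{dist}(\tau(w),X\setminus U)\ge1/L\qquad(w\in D_t).$$

**Theorem D.** *For every $k\ge\max(\ell,1)$ there is $R\ge k$ such that the following holds for every $L$ and all $t<t_0(k,L)$. Let $\tau$ be $(R,L)$-admissible on $D_t$, with $|j^Re_\tau|\le t^R$ on $D_t$. Then there is a definable $C^k$ transformation $\tilde\tau$ with the prescribed jets such that*
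$$\|\tilde\tau-\tau\|_k\le t^k\qquad\text{and}\qquad j^ke_{\tilde\tau}=0\ \text{ on }D_t .$$

**Conventions.** We write $D=D_t$ and $D_v=D\cap X_v$, and always take $t$ small. Auxiliary objects independent of $\tau$ are chosen definably in $t$. This is done by decomposing total spaces into cells, or by working over the real closed field of definable germs at $t=0^+$.

The letter $C$ denotes constants independent of $t$ and $\tau$. They may depend on $L$, but exponents never do.

The proof is by induction on $\sum_v\dim D_v$, where $\dim\emptyset=-1$. This sum is constant for small $t$.

### The case where $D$ is finite

Consider tuples $z=(q_w)_{w\in D}$ of $k$-jets. Let $\mathcal K_t$ be the compact set of those that have norm at most $1/t$, have the prescribed $\ell$-jets, and have values at distance at least $t$ from $X\setminus U$. Put
$$E_t(z)=\big(j^k_w(g\circ q_w-q_{f(w)}\circ f)\big)_{w\in D}.$$

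Given $N$, consider the points of $\mathcal K_t$ at distance at least $t^N$ from all zeros of $E_t|_{\mathcal K_t}$. The infimum of $|E_t|$ over these points is positive or $+\infty$, and is definable in $t$. So it exceeds $t^{R-1}$ for large $R$. The jets of $\tau$ are therefore within $t^N$ of a zero.

The points of $D$ are $t^M$-separated for some $M$. Correct the jets of $\tau$ using semialgebraic bump functions of radius $t^M/3$. The correction has $C^k$ norm at most $Ct^{N-kM}$, so $N>kM+k$ suffices.

### The inductive step

Suppose $d=\max_v\dim D_v>0$. Since the root space is a point, there is a vertex $v$ with
$$\dim D_v=d>\dim D_{v^+}.$$

#### Step 1. The generic part and the anchors

The set of $y\in D_v$ that have infinitely many preimages in $D$ under some iterate of $f$ has dimension less than $d$. Apply smooth cell decomposition in the variables $(t,y)$. We obtain finitely many cells whose $t$-slices are $d$-dimensional and cover $D_v$ up to a set of smaller dimension. We can arrange that, over each cell, the points of $D$ sent to $y$ by an iterate of $f$ form a configuration
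$$x(y)=(x_u(y))_{u\in\Gamma},\qquad x_o(y)=y,$$
of distinct points depending smoothly on $(t,y)$.

Choose $r\ge k$ so that Lemma 4 applies to every cell. From each cell remove the points where $\Lambda_r$, or the differential of $f$ along the slice, has non-maximal rank. From each slice also remove $\Pi$ and the closure of the rest of $D_v$. By (F2), these removals have dimension less than $d$ in each slice, for small $t$.

Let $T\subset D_v$ be the union of what remains. It is a smooth manifold, open in $D$, with $\dim(D_v\setminus T)<d$. The fibres of $f|_T$ are smooth manifolds. The pieces of $T$ coming from different cells are open and closed in $T$. We treat them simultaneously, taking maxima of the exponents that occur. On each piece, $\Gamma$ and $c=\operatorname{rank}\Lambda_r$ are constant.

Let $S$ be the set of all points $x_u(y)$ with $y\in T$, and let $F=D\setminus S$. Since $S$ is the union of the iterated preimages of $T$ in $D$, it is open in $D$. Hence $F$ is compact. Also $f(F)\subset F$ and $\Pi\subset F$. The images of the pieces under the maps $x_u$ are disjoint closed submanifolds of $X\setminus F$. We call them *sheets*.

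Define the weight
$$\lambda(w)=t\min(1,\operatorname{dist}(w,F)).$$
The sets $\{w\in S:\operatorname{dist}(w,F)\ge s\}$ are compact. By Lemma 1, each of $\lambda(y)$ and $\lambda(x_u(y))$ is therefore bounded below by a fixed power of the other. Since $\lambda\le t$, any constant $C$ can be absorbed by one power of $\lambda$.

Choose a definable set $A\subset T$ of *anchors* that meets every connected component of every fibre of $f|_T$, with $f|_A$ finite-to-one. To do so, decompose the graph of $f|_T$ into cells over $X_{v^+}$ and choose one point in each fibre of each cell. Then $\dim A\le\dim D_{v^+}<d$. Put
$$D'=F\cup\{w\in D:\ f^i(w)\in\overline A\ \text{ for some }i\ge0\}.$$
This set is compact, contains $\Pi$, and satisfies $f(D')\subset D'\subset D$. Moreover $D'_v=(D_v\setminus T)\cup\overline A$ has dimension less than $d$. So the induction hypothesis applies to $D'$.

*Order of the remaining choices.* The integers $M_0,M,M_1,\nu$ below depend only on the data already fixed. We then choose $N$ large, then $k'$ large, and finally take $R$ from the induction hypothesis for $(D',k')$.

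#### Step 2. Applying the induction hypothesis

Let $k'\ge r+k+1$. The induction hypothesis gives $\tau'$ with
$$\|\tau'-\tau\|_{k'}\le t^{k'},\qquad j^{k'}e_{\tau'}=0\ \text{ on }D'.$$
This $\tau'$ is $(k',2L)$-admissible on $D$, and $|j^{k'}e_{\tau'}|\le Ct^{k'}$ on $D$. Also, $e_{\tau'}$ has $C^{k'}$ norm at most $C$ within distance $t$ of $D$.

Let $w\in S$ and $\delta=\operatorname{dist}(w,F)$.

- If $\delta\le t$, Taylor's formula at a nearest point of $F$ gives $|j_w^{r+1}e_{\tau'}|\le C\delta^{k'-r-1}$, and $\delta^2\le\lambda(w)$.
- If $\delta>t$, then $|j_w^{r+1}e_{\tau'}|\le Ct^{k'}$, and $t^2\le\lambda(w)$.

Hence, for any given $N$, taking $k'$ large ensures
$$\big|\big(j^{r+1}_{x_u(y)}e_{\tau'}\big)_u\big|\le\lambda(y)^N\qquad(y\in T).\tag{4.1}$$

From now on $E=E^r$, and $\Omega_c,V,\omega$ refer to this map. Put
$$a(y)=\big(x(y),\,j^r_{f(y)}\tau'\big),\qquad z_0(y)=\big(j^r_{x_u(y)}\tau'\big)_u .$$
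Then $|E(a(y),z_0(y))|\le\lambda(y)^N$.

#### Step 3. A lower bound for the rank

Suppose that invertible $(r+1)$-jets $q_u$, $u\in\Gamma\cup\{*\}$, satisfy $E^{r+1}=0$ at $x(y)$. Write a variation of $q_u$ as $dq_u\cdot\xi_u$, with $\xi_*=0$. Differentiating the equation in $w$ shows that $(dg\circ q_u)\,dq_u$ and $(dq_{u^+}\circ f)\,df$ have the same $r$-jet. So $\partial_zE$ sends this variation to
$$\Big(j^r_{x_u}\big[(dq_{u^+}\circ f)\,(df\cdot\xi_u-\xi_{u^+}\circ f)\big]\Big)_u .$$
Thus $\partial_zE$ has the same rank $c$ as $\Lambda_r(x(y))$.

It follows that the continuous function $|E^{r+1}|+\omega$ is positive at all invertible jets over $y\in T$. Here $\omega$ is evaluated at the truncations to order $r$.

Restrict to jets with norm at most $1/t$, Jacobians at least $t$ in absolute value, and values at distance at least $t$ from $X\setminus U$. These include the jets of $\tau'$. Over $\{\operatorname{dist}(y,F)\ge s\}$ they form a compact set. By Lemma 1, $|E^{r+1}|+\omega\ge3\lambda(y)^{M_0}$ on them, for some $M_0\ge1$. For $N\ge M_0$, (4.1) now gives
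$$\omega(a(y),z_0(y))\ge2\rho(y),\qquad\text{where }\rho(y)=\lambda(y)^{M_0}.\tag{4.2}$$

#### Step 4. Exact jets exist at every point

Take $M$ from Lemma 3, and let $N>2M_0M$. Call $y\in T$ *good* if
$$\operatorname{dist}(z_0(y),V_{a(y)})\le\rho(y)^M .$$
Since $V$ is closed in $\Omega_c$, (4.2) shows that the good set is closed in $T$ and that the distance is attained at good points.

Let $y_0$ be good. Apply Lemma 3 with $\rho=\rho(y_0)$, at a point where this distance is attained. For $y$ near $y_0$, put $z(y)=P(a(y),z_0(y))$. By Lemma 3(b),
$$|z(y)-z_0(y)|\le2\lambda(y)^{N-M_0M}\le\rho(y)^M.\tag{4.3}$$
Together with Lemma 3(c), this gives:

> **(4.4)** A point $y$ near $y_0$ is good if and only if $z(y)\in V_{a(y)}$. In that case $z(y)$ is the unique point of $V_{a(y)}$ nearest to $z_0(y)$.

We claim that every point is good. Let $W$ be a connected component of a fibre of $f|_T$. The jet $p=j^r_{f(y)}\tau'$ is constant on $W$. Hence $a|_W$ is smooth, although $\tau'$ is only finitely differentiable. Let $W^\circ$ be the interior in $W$ of the set of good points of $W$.

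*The set $W^\circ$ is closed in $W$.* Let $y_0$ lie in its closure, so that $y_0$ is good. Take a product chart at $(a(y_0),z(y_0))$ and pull it back to $W_0\times\beta$, where $W_0$ is a small connected definable neighbourhood of $y_0$ in $W$. By (4.4) and (2.1), $E$ vanishes on the nonempty open set $(W^\circ\cap W_0)\times\beta$. By (F2) it vanishes on $W_0\times\beta$. By (2.1) and (4.4) again, all points of $W_0$ are good.

*The set $W^\circ$ is nonempty.* Let $y_0\in A\cap W$. For $u\in\Gamma\cup\{*\}$, let $Q_u$ be the Taylor polynomial of $\tau'$ of order $k'$ at $x_u(y_0)$. For $u\in\Gamma$ we have $x_u(y_0)\in D'$, so
$$\varepsilon_u=g\circ Q_u-Q_{u^+}\circ f$$
has zero $k'$-jet at $x_u(y_0)$.

By Lemma 4 and (2.1) applied to $H^r$, the set
$$\Sigma=\{(y,h):\ y\in W,\ H^r(x(y);h)=0\}$$
is a smooth manifold of codimension $c$ near $(y_0,\mathrm{id})$. Since the $Q_u$ are invertible germs, the map
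$$\Theta(y,h)=\big(y,\ (j^r_{x_u(y)}(Q_u\circ h_u))_u\big)$$
is a local diffeomorphism. It sends $(y_0,\mathrm{id})$ to $(y_0,z_0(y_0))$.

On $\Sigma$, the maps $f\circ h_u$ and $h_{u^+}\circ f$ have the same $r$-jet at $x_u(y)$, where $h_*=\mathrm{id}$. So on $\Sigma$ the $u$-component of $E\circ\Theta$ is
$$j^r_{x_u(y)}\big(g\circ Q_u\circ h_u-Q_{u^+}\circ h_{u^+}\circ f\big)=j^r_{x_u(y)}(\varepsilon_u\circ h_u).$$
This is $O\big(|(y,h)-(y_0,\mathrm{id})|^{k'+1-r}\big)$.

Apply Lemma 2 to the maps $(y,z)\mapsto E(x(y),p;z)$, where $y\in T\cap f^{-1}(b)$. They form a definable family indexed by $(t,b,p)$, so the resulting $\nu$ is independent of $\tau'$ and $k'$. Take $k'\ge r+\nu$.

By (4.2), some $\partial_zE_I$ has rank $c$ at $(y_0,z_0(y_0))$. Lemma 2, with the submanifold $\Theta(\Sigma)$, shows that $E$ vanishes on $\{y\in W,\ E_I=0\}$ near this point. Hence $V_{a(y)}$ contains points tending to $z_0(y_0)$ as $y\to y_0$ in $W$. So $y_0\in W^\circ$.

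Since $W$ is connected, the claim follows. By (4.4), the nearest points
$$z(y)=(q_u(y))_{u\in\Gamma}$$
form a definable $C^{k+1}$ map on $T$. It satisfies (4.3) and
$$E(a(y),z(y))=0.\tag{4.5}$$

#### Step 5. From jets to a transformation

Let $\operatorname{pr}$ be the nearest-point retraction onto $T$. Near the sheet indexed by $u$, where $u$ has distance $i$ from $o$ in $\Gamma$, put
$$\eta(w)=\operatorname{pr}(f^i(w)),\qquad \mu(w)=x_u(\eta(w)).$$
Then $\mu$ is a retraction onto the sheet. For $u\ne o$, we have $\eta(f(w))=\eta(w)$ near the sheet.

Choose disjoint definable neighbourhoods of the sheets on which $\eta$ is $C^{k+1}$ and
$$|w-\mu(w)|<\tfrac12\min(1,\operatorname{dist}(w,F)).$$
Choose a definable $C^{k+1}$ function $\chi:X\setminus F\to[0,1]$ that equals 1 near $S$ and has support in these neighbourhoods.

These choices are independent of $\tau'$. On $\operatorname{supp}\chi$, each of $\lambda(w)$ and $\lambda(\eta(w))$ is bounded below by a fixed power of the other. By Lemma 1, the derivatives of order at most $k+1$ of $\chi$ and of all the maps $x_{u'}\circ\eta$ are bounded there by a fixed power of $1/\lambda(w)$.

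On the neighbourhood of the sheet indexed by $u$, define
$$\theta(w)=\chi(w)\,\big(q_u(y)-j^r_{x_u(y)}\tau'\big)(w),\qquad y=\eta(w),$$
where the jets are evaluated as polynomials. Put $\theta=0$ elsewhere, including on $F$. By the chain rule, Lemma 3(b) and (4.3), on $X\setminus F$ we have
$$|j^{k+1}\theta|\le\lambda^{-M_1},\qquad|\theta|\le\lambda^{N'}.$$
Here $M_1$ is independent of $N$ and $k'$, and $N'\to\infty$ as $N\to\infty$.

On a ball of radius $\delta\le1$ centred at $w$, the standard interpolation inequality reads
$$|j_w^k\theta|\le C\big(\delta^{-k}\sup|\theta|+\delta\sup|j^{k+1}\theta|\big).$$
Take $\delta=\lambda(w)^{M_1+k+2}$. The ball avoids $F$, and on it $\lambda$ stays within a factor 2 of $\lambda(w)$. For large $N$ we obtain
$$|j^k\theta|\le\lambda^{k+1}.$$
Hence $\theta$ is $C^k$ on $X$, with zero $k$-jet on $F$.

Set $\tilde\tau=\tau'+\theta$. It is definable, and $\|\tilde\tau-\tau\|_k\le t^{k'}+t^{k+1}\le t^k$. Since $\Pi\subset F$ and $f(F)\subset F\subset D'$, it has the prescribed jets and $j^ke_{\tilde\tau}=0$ on $F$.

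Finally, let $w_0$ lie on the sheet indexed by $u$. Let $w$ be near $w_0$, and put $y=\eta(w)$ and $q_*(y)=j^r_{f(y)}\tau'$. Taylor's formula for $\tau'$ gives
$$\tilde\tau(w)=q_u(y)(w)+O(|w-\mu(w)|^{r+1}),$$
$$\tilde\tau(f(w))=q_{u^+}(y)(f(w))+O(|w-\mu(w)|^{r+1}).$$
For $u\ne o$, the second formula uses $\eta(f(w))=y$. For $u=o$, it uses $\theta=0$ on $X_{v^+}$. By (4.5),
$$e_{\tilde\tau}(w)=O(|w-\mu(w)|^{r+1})=O(|w-w_0|^{r+1}).$$
Since $r\ge k$, the $k$-jet of $e_{\tilde\tau}$ vanishes at $w_0$. This proves Theorem D. ∎

## 5. Proofs of Theorems A and C

We work with an arbitrary tree and an arbitrary structure as in §2. Analytic germs have globally subanalytic representatives. Compact analytic manifolds and analytic maps between them become globally subanalytic after analytic embedding in Euclidean spaces.

### Proof of Theorem A

**(1) ⇒ (3).** Let $\hat\tau$ be a formal equivalence, and let $\kappa\ge1$ be a Lipschitz constant for $f$ near the origins. If $v$ has distance $i$ from the root, let $D_t\cap X_v$ be the closed ball of radius $\kappa^{-i}t$ about the origin. Then $f(D_t)\subset D_t$. Let $\Pi$ be the set of origins, prescribe there the $k$-jets of $\hat\tau$, and take $R$ from Theorem D.

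Let $\tau$ be the truncation of $\hat\tau$ to degree $2R$, multiplied by a fixed semialgebraic $C^R$ cut-off function equal to 1 near the origins. For some fixed $L$ and all small $t$, it is $(R,L)$-admissible and
$$|j^Re_\tau|\le Ct^{R+1}\le t^R\quad\text{on }D_t.$$
Apply Theorem D for one such $t$. The resulting $\tilde\tau$ satisfies $g\circ\tilde\tau=\tilde\tau\circ f$ near the origins. It has the same $k$-jets there as $\hat\tau$, so it consists of diffeomorphism germs.

**(3) ⇒ (2)** is trivial.

**(2) ⇒ (1).** This is a standard argument. Let $Z_k$ be the set of invertible $k$-jets fixing the origins that solve the equation to order $k$. It is nonempty. It is a principal homogeneous space under the real algebraic group $G_k$ defined in the same way with $g=f$.

For $j\ge k$, the images of $G_j$ in $G_k$ form a decreasing chain of semialgebraic subgroups. These are Lie groups with finitely many components, so the chain stabilizes. The images of $Z_j$ in $Z_k$ are nested orbits of these subgroups, so they stabilize too. Hence $\varprojlim Z_k\neq\emptyset$. ∎

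### Proof of Theorem C

Let $Y=\bigsqcup Y_v$ be the union of the given manifolds. Embed each as $Y_v\subset\mathbb R^n\times0\subset\mathbb R^{2n}=X_v$, and add a one-point root. Let $\varrho:U\to Y$ be the nearest-point retraction of a definable tubular neighbourhood. Apply Theorem D to the diagrams $f\circ\varrho$ and $g\circ\varrho$, with $D_t=Y$ and $\Pi=\emptyset$. Put $r=R+1$.

Let $\sigma:Y\to Y$ be a $C^r$ equivalence. If $\mathcal N$ is the normal bundle of $Y_v$ in $\mathbb R^n$, then $d\sigma$ gives a $C^R$ isomorphism
$$\mathcal N\oplus\mathbb R^n=\mathcal N\oplus\sigma^*TY_v\oplus\sigma^*\mathcal N\ \cong\ \mathcal N\oplus TY_v\oplus\sigma^*\mathcal N\ \cong\ \sigma^*(\mathcal N\oplus\mathbb R^n).$$
So $\sigma$ lifts to the normal bundle of $Y$ in $X$. It therefore extends to a $C^R$ diffeomorphism $\bar\sigma$ between neighbourhoods of $Y$, with $\varrho\circ\bar\sigma=\sigma\circ\varrho$. Then $(g\circ\varrho)\circ\bar\sigma=\bar\sigma\circ(f\circ\varrho)$ near $Y$.

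Cut $\bar\sigma$ off away from $Y$. Approximate it in $C^R$ by polynomials multiplied by a fixed semialgebraic cut-off function. Close approximations $\tau$ are $(R,L)$-admissible for a fixed $L$. For each small $t$, a sufficiently close one satisfies $|j^Re_\tau|\le t^R$ on $Y$. Theorem D then gives $\tilde\tau$ with
$$g\circ\varrho\circ\tilde\tau=\tilde\tau\circ f\quad\text{on }Y.$$

Put $\tilde\sigma=\varrho\circ\tilde\tau|_Y$. The left side above takes values in $Y$, so applying $\varrho$ gives $g\circ\tilde\sigma=\tilde\sigma\circ f$. The map $\tilde\sigma$ is definable and $C^k$, and it can be made arbitrarily $C^k$ close to $\sigma$. When it is close enough, it is a diffeomorphism. ∎

## 6. Proof of Theorem B

Put $c_j(u)=\prod_{i=1}^j(u-1/i)$, and define
$$\psi(u,w)=\sum_{j\ge1}c_j(u)\,w^{j!},\qquad h_k(u,w)=\sum_{j\ge k}\frac{c_j(u)}{u-1/k}\,w^{j!}.$$
The coefficients of $h_k$ are polynomials in $u$. All these series are holomorphic and bounded by 1 on $\{|u|<1,\ |w|<1/4\}$. Hence
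$$h(u,s,w)=\sum_{k\ge2}s^{k!}h_k(u,w)$$
is analytic near 0. Set
$$\varphi(u,s,w)=(u,\ s,\ sw,\ s\psi(u,w)),\qquad f=(\varphi,0),\qquad g=(\varphi,h).$$

**The germs are formally equivalent.** For $y=(y_1,\dots,y_4)$, let
$$P_k(y)=y_2^{k!-1}y_4-\sum_{1\le j<k}c_j(y_1)\,y_2^{k!-j!}\,y_3^{j!}.$$
Then
$$P_k\circ\varphi=(u-1/k)\,s^{k!}h_k.\tag{6.1}$$
Each $y_1-1/k$ is a unit in $\mathbb R[[y]]$, and $P_k$ has order $k!$. So
$$\hat H=\sum_{k\ge2}\frac{P_k}{y_1-1/k}$$
is a formal series of order at least 2, and $\hat H\circ\varphi=h$. The formal diffeomorphism $(y,y_5)\mapsto(y,y_5+\hat H(y))$ carries $f$ to $g$.

**The map $\varphi$ has no formal relations along the $u$-axis.** We claim that, for real $|a|<1$, the homomorphism
$$\varphi_a^*:\mathbb R[[y_1-a,y_2,y_3,y_4]]\to\mathbb R[[u-a,s,w]]$$
is injective. It sends a series $G_m$ that is homogeneous of degree $m$ in $(y_2,y_3,y_4)$ to $s^mG_m(u,1,w,\psi)$. So it suffices to show that $\psi\in K[[w]]$ is transcendental over $K(w)$, where $K=\mathbb R((u-a))$.

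This is Liouville's argument. Suppose $Q(w,\psi)=0$ for a nonzero polynomial $Q$ over $K$. The partial sums $\psi_j$ are distinct, so $Q(w,\psi_j)\ne0$ for large $j$. This polynomial in $w$ has degree $O(j!)$ and order at least $(j+1)!$, which is impossible.

**The germs are not $C^\infty$ equivalent.** Suppose $g\circ\tau=\pi\circ f$ for smooth diffeomorphism germs $\tau,\pi$. The last component $G$ of $\pi^{-1}$ satisfies $G\circ g=0$ near 0, and $dG(0)\ne0$.

Let $\hat G$ be its Taylor series. The series $\hat G(y,\hat H(y))$ lies in $\ker\varphi_0^*$, so it is zero. Since $\hat H$ has order at least 2, we get $\partial G/\partial y_i(0)=0$ for $i\le4$. Hence $\partial G/\partial y_5(0)\ne0$. By the implicit function theorem, there is a smooth function $H$ with $h=H\circ\varphi$ on a neighbourhood of 0.

Choose $k\ge2$ so that $(1/k,0,0)$ lies in the interior of this neighbourhood. Take the Taylor series of $H$ at $(1/k,0,0,0)$, and let $H_{k!}$ be its part of degree $k!$ in $(y_2,y_3,y_4)$. Comparing powers of $s$ gives $\varphi^*_{1/k}H_{k!}=s^{k!}h_k$. By (6.1) and injectivity,
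$$(y_1-1/k)\,H_{k!}=P_k .$$
But the coefficient of $y_2^{k!-1}y_4$ in $P_k$ is 1, which is not divisible by $y_1-1/k$ in $\mathbb R[[y_1-1/k]]$. This is a contradiction. ∎
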